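# Markov decision processes can be solved in time nearly linear in the transition table, at every discount and temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm that computes an $\varepsilon$-optimal policy of a discounted Markov decision process with $n$ states and $m$ state-action pairs in $mn\cdot\mathrm{polylog}\frac{m}{(1-\gamma)\varepsilon}$ arithmetic operations. The same bound holds for the entropy-regularized problem at every temperature. The transition table has $mn$ entries, and the bound is optimal up to logarithmic factors. Such a bound was previously known only when the horizon is at most about $\sqrt n$, or when there are at least about $\sqrt n$ actions per state. The algorithm does not use fast matrix multiplication. It solves a short sequence of entropy-regularized problems in which the entropy of each action is weighted by an effective resistance.

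## 1. Introduction

A Markov decision process (MDP) has a set $S$ of $n$ states and a set $I$ of $m\ge n$ state-action pairs, which we call actions. Action $i$ belongs to state $s_i$, has reward $r_i\in[-1,1]$, and leads to state $t$ with probability $P(t|i)$. A policy $\pi$ is a probability vector on each nonempty set $I_s=\{i:s_i=s\}$. For a discount $\gamma\in(0,1)$ and a temperature $\tau\in[0,1]$, put

$$V^\pi(s)=\mathbb E\Big[\sum_{k\ge0}\gamma^k\big(r_{i_k}-\tau\log\pi_{i_k}\big)\ \Big|\ \text{start at }s\Big],\qquad V^*=\max_\pi V^\pi,\qquad H=\frac1{1-\gamma}.$$

The case $\tau=0$ is the ordinary MDP. Larger temperatures reduce to this setting by rescaling. A KL penalty to a reference policy $\pi^0$ is handled by adding $\tau\log\pi^0_i$ to $r_i$.

Müller and Cayci [1] show that the regularized optimal policies $\pi^*_\tau$ form a central path, which is traced by the natural policy gradient flow. They show that it approaches an optimal policy at a rate of about $e^{-\Delta/\tau}$, where $\Delta$ is an action gap. They use this to bound the work needed to solve an MDP through regularization. We address the underlying question: *how much work does it take to compute an optimal policy, or any prescribed point of this path?*

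Throughout, $\Gamma=4mH/\varepsilon$, and $\tilde O$ hides powers of $\log\Gamma$. We count operations on real numbers, including $\exp$, $\log$ and square roots, at unit cost. *Negligible* means at most $\Gamma^{-c}$ for a constant $c$ as large as we wish. *With high probability* (w.h.p.) means with negligible failure probability.

### Previous results

The best previous high-accuracy bounds known to us are listed below; see also the recent account in [2]. Here $\mathrm{nnz}\le mn$ is the number of nonzero transition probabilities. All rows but the first are for $\tau=0$.

| Method | Time |
|---|---|
| Value iteration; natural policy gradient, with or without entropy [3, 4] | $\tilde O(\mathrm{nnz}\cdot H)$ |
| Variance-reduced value iteration [5] | $\tilde O(\mathrm{nnz}+mH^2)$, $\ \tilde O(mn+m\sqrt n\,H)$ |
| Lee–Sidford interior point method [6] | $\tilde O(\sqrt n\,(\mathrm{nnz}+n^2))$ |
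| van den Brand et al. [7] | $\tilde O(mn+n^{2.5})$ |
| General linear programming [8] | $\tilde O(m^{\omega+o(1)})$ |

The bound $\omega\le 9/4$ on the matrix multiplication exponent was announced in [9]. With two actions per state and a long horizon, no method in the table beats $n^\omega$, even when transitions are sparse.

### The result

**Theorem 1.** There is a randomized algorithm that, given any MDP, $\tau\in[0,1]$ and $\varepsilon\in(0,1)$, runs in time $\tilde O(mn)$ and w.h.p. returns a policy $\pi$ and a vector $V$ with $\|V^\pi-V^*\|_\infty\le\varepsilon$ and $\|V-V^*\|_\infty\le\varepsilon$.

There is no assumption on gaps, mixing times or distribution mismatch. We note three consequences.

* **Exact policies.** For $\tau=0$, the greedy policy for $V$ is deterministic and $2\varepsilon H$-optimal. It is exactly optimal once $2\varepsilon$ is below the smallest positive action gap. So the gap enters the cost only polylogarithmically.
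* **The central path.** For $\tau>0$, the standard inequality $V^*(s)-V^\pi(s)\ge\tau\,\mathrm{KL}(\pi(\cdot|s)\,\|\,\pi^*_\tau(\cdot|s))$ shows that $\pi$ approximates $\pi^*_\tau$. By [1], the natural policy gradient flow from the uniform policy can therefore be evaluated at any time $t\ge1$ in $\tilde O(mn)\cdot\mathrm{polylog}(2t)$ operations.
* **Optimality.** For $m\ge2n$ and $\varepsilon<1/(2n)$, every algorithm must read $\Omega(mn)$ table entries. To see this, take $\gamma=1/2$ and $\tau=0$. Make half the states absorbing, with rewards split evenly between $0$ and $1$. Let all other actions have reward $0$ and lead to a uniform absorbing state. In one random action, move the probability of a random bad state to a random good state. An $\varepsilon$-optimal policy must give that action probability above $3/4$, and only two entries reveal it.

The logarithmic factors are large, and we have not optimized them. For sparse inputs with short horizons or very many actions, [5] and [6] can still be faster.

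### Approach and credits

We work with occupancy measures, on which the regularized objective is concave [1, 10]. The current policy defines an electrical network. We maintain the invariant that the transitions of the *unknown* optimal policy have total effective resistance $O(n)$ in this network. The proof has three parts.

1. Under the invariant, reducing the optimality gap by a constant factor only requires solving a normalized bilinear game to accuracy $1/\tilde O(n)$, whatever the horizon (Sections 3 and 4).
2. This game can be solved in $\tilde O(n)$ steps of cost $\tilde O(m)$, although its matrix is dense (Section 5).
3. Entropy regularization with a resistance bonus restores the invariant, using $\tilde O(1)$ such games (Section 6).

The invariant is the trace criterion from optimal experimental design. Lemma 3 is related to spectrally thin trees [11]. The game solver builds on mirror prox [12], Sherman's regularizer and its later analyses [13], sampling from the difference [14], and randomly refreshed anchors [15]. The new step there is to use one anchor for each magnitude scale of the matrix entries, within Sherman's geometry.

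## 2. Preliminaries

### Flows

Define $B\in\mathbb R^{I\times S}$ by $(BW)_i=W(s_i)-\gamma\sum_tP(t|i)W(t)$. A *flow* is a vector $x\ge0$ with $B^\top x=\mathbf 1$. Flows correspond bijectively to policies through

$$\nu^\pi_i=d(s_i)\,\pi_i,\qquad d=(\mathrm{Id}-\gamma P_\pi^\top)^{-1}\mathbf 1\ge\mathbf 1,$$

where $P_\pi$ is the transition matrix of $\pi$. Every flow has total mass $nH$. For any $x\ge0$, put

$$\mathcal H(x)=\sum_ix_i\log\frac{\sum_{j\in I_{s_i}}x_j}{x_i},\qquad J(x)=\langle r,x\rangle+\tau\mathcal H(x).$$

The conditional entropy $\mathcal H$ is nonnegative, concave and positively homogeneous. Hence it is superadditive and monotone.

We have $J(\nu^\pi)=\sum_sV^\pi(s)$. Let $J^*$ be the maximum of $J$ over flows. Since one policy is optimal at all states simultaneously,

$$\|V^*-V^\pi\|_\infty\le J^*-J(\nu^\pi).\tag{1}$$

### Networks

Add a vertex $0$ and write $\bar S=S\cup\{0\}$. Put $p_i(t)=\gamma P(t|i)$ for $t\in S$, and $p_i(0)=1-\gamma$. Each $x\ge0$ defines an undirected network on $\bar S$ with energy

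$$\mathcal E_x(W)=\sum_{s\in S}(W(s)-W(0))^2+\sum_ix_i\sum_{t\in\bar S}p_i(t)\,(W(s_i)-W(t))^2 .$$

Its effective resistance $R_x(s,t)=\max_W(W(s)-W(t))^2/\mathcal E_x(W)$ is a metric bounded by $2$. If $x$ is a flow, the total conductance is at most $2nH$, so $R_x(s,t)\ge1/(2nH)$ for $s\ne t$.

Let $U(x)\succeq\mathrm{Id}$ be the matrix of $\mathcal E_x$ on functions with $W(0)=0$. Define

$$R_x(i)=\sum_tp_i(t)R_x(s_i,t),\qquad \mathrm{cov}(x,x')=\sum_ix'_iR_x(i)=\operatorname{tr}\!\big(U(x)^{-1}(U(x')-\mathrm{Id})\big).$$

This is linear in $x'$. It is convex and nonincreasing in $x$, because matrix inversion is operator convex and order reversing. Also,

$$\mathrm{cov}(x,x)\le n,\qquad \mathrm{cov}(x,x')\le2\|x'\|_1,\qquad \mathrm{cov}(\theta x,x')\le\theta^{-1}\mathrm{cov}(x,x')\quad(0<\theta\le1).\tag{2}$$

### Cited algorithms

We use the following published results. Each succeeds w.h.p.

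**(T1) Directed Laplacian solvers [16].** A linear system in $\mathrm{Id}-\gamma P_\pi$ or its transpose, with right-hand side of norm $\mathrm{poly}(\Gamma)$, can be solved to negligible error in time $\tilde O(n^2)$.

**(T2) Resistances and sparsifiers [17].** Let $\|x\|_1\le\mathrm{poly}(\Gamma)$. In time $\tilde O(mn)$ one can compute a number in $[R_x(s,t),2R_x(s,t)]$ for every pair $s,t$. In the same time one can compute a network with $\tilde O(n)$ edges whose energy satisfies $\frac12\mathcal E_x\le\tilde{\mathcal E}\le\mathcal E_x$. The constant $2$ may be replaced by any constant above $1$. A Dirichlet problem in the sparse network can be solved to negligible error in time $\tilde O(n)$. (Since $U(x)\succeq\mathrm{Id}$, edges of negligible conductance can be dropped first, so weight ratios are $\mathrm{poly}(\Gamma)$.)

**(T3) Random hierarchies [18].** Take a graph on $\bar S$ whose shortest-path distances lie in $[1/(2nH),4]$. In time $\tilde O(n^2)$ one can sample $O(\log\Gamma)$ nested partitions, running from the singletons up to $\{\bar S\}$, with the following properties. Each cluster $c$ has diameter at most a scale $\rho_c$, which depends only on its level and doubles from one level to the next. If $c(s,t)$ is the lowest cluster containing $s\ne t$, then $\mathbb E\,\rho_{c(s,t)}$ is at most $O(\log\Gamma)$ times the distance from $s$ to $t$.

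Finally, $\Delta_N$ is the probability simplex in $\mathbb R^N$, and $\mathrm{Ent}(u)=\sum_iu_i\log u_i\in[-\log N,0]$.

## 3. Green's functions of a policy

In this section and the next, fix a flow $\nu=\nu^\pi$ and write $\mathcal E=\mathcal E_\nu$ and $R=R_\nu$. Put $L=\operatorname{diag}(d)(\mathrm{Id}-\gamma P_\pi)$.

For $f\in\mathbb R^S$, let $f\nu$ be the vector with entries $f(s_i)\nu_i$. Then $B^\top(f\nu)=L^\top f$. So for every $x$,

$$\varphi(x):=L^{-\top}(\mathbf 1-B^\top x)\qquad\text{satisfies}\qquad B^\top\big(x+\varphi(x)\nu\big)=\mathbf 1.\tag{3}$$

Thus $\|\varphi(x)\|_\infty$ measures how far $x$ is from being a flow. Its coordinates are $\varphi_j(x)=\langle\mathbf 1-B^\top x,G_j\rangle$, where $G_j=L^{-1}e_j$ is a Green's function. We set $G_j(0)=0$.

**Lemma 2.** For every $j\in S$:

(a) $|G_j(s)-G_j(t)|\le2R(s,t)$ for all $s,t\in\bar S$.

(b) If $X\subseteq\bar S$ has $R$-diameter at most $\rho$, then some function of energy at most $4\rho$ agrees with $G_j$ on $X$.

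*Proof.* Put $f(u,v)=\sum_{i\in I_u}\nu_ip_i(v)$ for $u\in S$, and $f(0,v)=1$ for $v\in S$. Since $\nu$ is a flow, $f$ is a strongly connected circulation on $\bar S$. Also $\mathcal E(W)=\sum_{u,v} f(u,v)(W(u)-W(v))^2$.

The operator $(\mathcal LW)(u)=\sum_vf(u,v)(W(u)-W(v))$ has zero row and column sums, and its $S\times S$ block is $L$. Hence $\mathcal LG_j=e_j-e_0$ and $\langle W,\mathcal LW\rangle=\frac12\mathcal E(W)$.

(a) For $s\neq t$, let $\psi$ solve $\mathcal L^\top\psi=e_s-e_t$. Then $G_j(s)-G_j(t)=\psi(j)-\psi(0)$. By the maximum principle for the reversed circulation, $\psi$ is largest at $s$ and smallest at $t$. So $|\psi(j)-\psi(0)|\le\psi(s)-\psi(t)$. Finally,

$$\psi(s)-\psi(t)=\langle\psi,\mathcal L^\top\psi\rangle=\tfrac12\mathcal E(\psi)\ge\frac{(\psi(s)-\psi(t))^2}{2R(s,t)},$$

so $\psi(s)-\psi(t)\le 2R(s,t)$.

(b) By (a), $G_j(X)$ lies in an interval of length $2\rho$. Let $\chi$ be the projection of $\mathbb R$ onto this interval, and let $\Phi$ be a primitive of $\chi$. Since $\Phi$ is convex with 1-Lipschitz derivative,

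$$\tfrac12(\chi(a)-\chi(b))^2\le\Phi(b)-\Phi(a)+\chi(a)(a-b).$$

Take $a=G_j(u)$ and $b=G_j(v)$, multiply by $f(u,v)$, and sum. The $\Phi$ terms cancel because $f$ is a circulation. This leaves

$$\tfrac12\mathcal E(\chi\circ G_j)\le\langle\chi\circ G_j,\mathcal LG_j\rangle=\chi(G_j(j))-\chi(G_j(0))\le2\rho.\qquad\square$$

Part (a) bounds each increment of $G_j$ within $X$ by $2\rho$. Along a suitable tree, nearly the same bound holds for the Euclidean norm of all the increments together.

**Lemma 3.** There is $\kappa=O(\log\Gamma)$ with the following property. Given the sparse network of (T2) and a set $X$ of $R$-diameter at most $\rho$, one can build in time $\tilde O(n|X|)$ a rooted tree on $X$ that w.h.p. has depth at most $\kappa$ and satisfies

$$\sum_{t\ne\mathrm{root}}\big(G_j(t)-G_j(\mathrm{parent}(t))\big)^2\le\kappa^2\rho^2\qquad\text{for all }j\in S .$$

*Proof.* Start with the active set $Y=X$, and repeat the following round while $|Y|\ge2$.

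Let $k(u,v)$ be the conductances of the Schur complement of the sparse network onto $Y$, and put $k(u)=\sum_{v\neq u}k(u,v)$. Each $u\in Y$ independently chooses $u'\in Y\setminus\{u\}$ with probability $k(u,u')/k(u)$, and flips a fair coin. If $u$ has tails and $u'$ has heads, then $u$ takes $u'$ as its parent and leaves $Y$.

*Depth.* Each vertex leaves with probability $1/4$, and $Y$ never becomes empty. So $\mathbb E(|Y|-1)$ shrinks by a factor $3/4$ per round, and w.h.p. there are $O(\log\Gamma)$ rounds. The depth is at most the number of rounds.

*Time.* The number $k(u,v)$ is the current entering $v$ when $u$ is held at potential $1$ and $Y\setminus\{u\}$ at potential $0$. So one Dirichlet problem gives the law of $u'$, up to negligible total variation error.

*Increments.* The solution of that Dirichlet problem has energy $k(u)$. Since $\tilde{\mathcal E}\ge\frac12\mathcal E$, this gives $k(u)\ge1/(2\rho)$. The Schur complement energy of a function on $Y$ is the least energy of any extension. Hence Lemma 2(b) gives

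$$\sum_{\{u,v\}\subseteq Y}k(u,v)(G_j(u)-G_j(v))^2\le4\rho,\qquad\text{so}\qquad \mathbb E\sum_{u\in Y}(G_j(u)-G_j(u'))^2\le16\rho^2 .$$

Given $Y$, the terms of the last sum are independent, and each is at most $4\rho^2$. By the Chernoff bound, the sum is $O(\rho^2\log\Gamma)$ w.h.p. Add over the rounds and take a union bound over $j$. $\square$

## 4. Encoding the flow constraints

Call a matrix *normalized* if every row has $\ell_1$ norm at most $1$, its columns are partitioned into blocks, and every row has nonzero entries in only $\tilde O(1)$ blocks. We write $z_b$ for the restriction of a vector $z$ to block $b$.

**Proposition 4.** Let $\delta\in(0,1)$, and let $x^*$ be a fixed flow with $\mathrm{cov}(\nu,x^*)\le20n$. In time $\tilde O(mn)$, and without knowing $x^*$, one can compute:

* numbers $M,\Lambda\ge n$ of size $\tilde O(n/\delta)$, and weights $\bar\rho_i\ge R_\nu(i)$ for $i\in I$;
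* a normalized matrix $C\in\mathbb R^{N\times K}$ with $N=\tilde O(m)$ and $K=\tilde O(n)$, whose row indices include $I$;
* a vector $y\in\mathbb R^K$.

For $u\in\Delta_N$, put

$$x(u)_i=Mu_i/\bar\rho_i\quad(i\in I),\qquad \mathrm{pen}(u)=\Lambda\sum_b\|(C^\top u-y)_b\|_2 .$$

Except with probability $\delta$ plus a negligible amount:

(i) $\|\varphi(x(u))\|_\infty\le\mathrm{pen}(u)$ for every $u\in\Delta_N$;

(ii) some $u^*\in\Delta_N$ has $x(u^*)=x^*$ and $\mathrm{pen}(u^*)=0$.

*Proof.* Apply (T3) to the complete graph whose lengths are the resistance estimates from (T2). Since $R$ is a metric, the shortest-path distances lie between $R$ and $2R$. We treat clusters on different levels as distinct, and we identify each bottom cluster with its vertex.

For every cluster $c$, build a tree $T_c$ on $c$ with root $o_c$ by Lemma 3. Since $\sum_c|c|=\tilde O(n)$, this takes time $\tilde O(n^2)$.

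*Columns.* A vector $z\in\mathbb R^K$ has two kinds of blocks.

* Each cluster $c$ below the top has a one-coordinate block $z_c$.
* Each cluster $c$ with $|c|\ge2$ has a block $(z_{c,t})_{t\in c\setminus\{o_c\}}$.

Let $c^+$ be the parent cluster of $c$. Define linear functions of $z$ by $W(\mathrm{top})=0$, $W_c(o_c)=0$, and

$$W(c)=W(c^+)+2\rho_{c^+}z_c,\qquad W_c(t)=W_c(\mathrm{parent}_{T_c}(t))+\kappa\rho_cz_{c,t}.$$

For $t\in c$, the coefficient vector of $W(t)-W(c)$ has $\ell_1$ norm at most $4\rho_c$. That of $W_c(t)$ has $\ell_1$ norm at most $\kappa^2\rho_c$.

*Rows.* We use one linear form and one weight for each action $i$, and for each pair $(c,t)$ with $t\in c$:

$$\ell_i(z)=\sum_{t\ne s_i}p_i(t)\big[W(s_i)-W(c(s_i,t))-W_{c(s_i,t)}(t)\big],\qquad\bar\rho_i=\sum_{t\ne s_i}p_i(t)\rho_{c(s_i,t)},$$

$$\ell_{c,t}(z)=W(c)+W_c(t)-W(t),\qquad\bar\rho_{c,t}=\rho_c .$$

Clearly $\bar\rho_i\ge R_\nu(i)$. Each form $\ell_a$ has coefficient norm at most $(4+\kappa^2)\bar\rho_a$.

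The form $\ell_i$ involves only blocks of clusters containing $s_i$. The form $\ell_{c,t}$ involves only blocks of clusters containing $t$. So each form meets $O(\log\Gamma)$ blocks. Each can be written out in time $\tilde O(n)$ using subtree sums.

Let $C$ have the rows $\ell_a/((4+\kappa^2)\bar\rho_a)$, together with one zero row. With $M$ chosen below, put $\Lambda=(4+\kappa^2)M$. Define $y$ by $\Lambda\langle y,z\rangle=\sum_{s\in S}(W(s)-W(0))$. Writing $x_a=Mu_a/\bar\rho_a$ for both kinds of forms, we have

$$\Lambda\langle C^\top u-y,z\rangle=\sum_ax_a\ell_a(z)-\sum_{s\in S}(W(s)-W(0)).\tag{4}$$

The number $\mathrm{pen}(u)$ is the maximum of (4) over all $z$ whose blocks have Euclidean norm at most $1$.

(i) Fix $j$. Choose $z$ so that $W(c)=G_j(o_c)-G_j(o_{\rm top})$ and $W_c(t)=G_j(t)-G_j(o_c)$. All blocks of $z$ have norm at most $1$, by Lemmas 2(a) and 3. For this $z$ we have $\ell_i=(BG_j)_i$ and $\ell_{c,t}=0$. So (4) equals $-\varphi_j(x(u))$. Using both $z$ and $-z$ proves (i).

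(ii) Put $x_i=x_i^*$, and let $x_{c,t}$ be the sum of $x^*_ip_i(t)$ over all $i$ with $s_i\ne t$ and $c(s_i,t)=c$. For every $z$,

$$\sum_ax_a\ell_a(z)=\sum_ix_i^*\sum_tp_i(t)(W(s_i)-W(t))=\sum_{s\in S}(W(s)-W(0)),$$

where the last equality uses $B^\top x^*=\mathbf 1$. So (4) vanishes identically.

Moreover, $\sum_a\bar\rho_ax_a=2\sum_i\bar\rho_ix^*_i$. By (T3), its expectation is $O(\log\Gamma)\,\mathrm{cov}(\nu,x^*)$. By Markov's inequality, for a suitable $M=O(n\log\Gamma/\delta)$ the sum is at most $M$ with probability at least $1-\delta$. In that case set $u^*_a=\bar\rho_ax_a/M$, and put the remaining mass on the zero row. $\square$

## 5. Solving the regularized game

The notation in this section is local. The function $\mathcal H$ denotes conditional entropy for any fixed partition of the rows into groups, and $\lambda u$ is the entrywise product.

**Theorem 5.** Let $C\in\mathbb R^{N\times K}$ be normalized, let $\sigma\ge0$ and $\lambda\in\mathbb R^N_{\ge0}$, and put

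$$h(u)=\langle a,u\rangle+\sigma\,\mathrm{Ent}(u)-\mathcal H(\lambda u),\qquad f(u)=h(u)+\sum_b\|(C^\top u-y)_b\|_2 .$$

Assume that $N,K,\sigma,1/\alpha$, the entries of $a,y,\lambda$, and the reciprocals of the nonzero $\lambda_i$ have size at most $\mathrm{poly}(\Gamma)$. Then one can find, w.h.p., a point $u\in\Delta_N$ with $f(u)\le\min_{\Delta_N}f+\alpha$ in expected time $\tilde O\big((N+K)(K+1/\alpha)\big)$.

*Proof.* Write $i\sim b$ if row $i$ meets block $b$. Let $q=\tilde O(1)$ bound the number of blocks met by a row. Discard blocks met by no row, since they add a constant to $f$.

We work with points $w=(u,z)$, where $u\in\Delta_N$ and $\|z_b\|\le1$ for all $b$. Unmarked norms are Euclidean. The notation $X\lesssim Y$ means $X\le\tilde O(1)\,Y$, with a factor independent of the step size $\eta$ chosen below.

**Step 1: geometry.** Put $\mu_b(u)=\sum_{i\sim b}u_i$ and $\beta=13q$. Define

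$$\omega(w)=\beta\,\mathrm{Ent}(u)+\sum_b\mu_b(u)\|z_b\|^2,$$

$$\mathrm{dist}(w,w')^2=\|\sqrt u-\sqrt{u'}\|^2+\sum_b\big\|\sqrt{\mu_b(u)}\,z_b-\sqrt{\mu_b(u')}\,z'_b\big\|^2 .$$

The function $\mathrm{dist}$ obeys the triangle inequality. The range of $\omega$ is at most $\Omega=\beta\log N+q$.

Let $\|v\|_{(b)}$ be the Euclidean norm of $v$ on the rows $i\sim b$. Then

$$\big|\sqrt{\mu_b(u)}-\sqrt{\mu_b(u')}\big|\le\|\sqrt u-\sqrt{u'}\|_{(b)},\qquad\sum_b\|v\|_{(b)}^2\le q\|v\|^2.\tag{5}$$

Abbreviate $\mu_b=\mu_b(u)$ and $\mu_b'=\mu_b(u')$. For $u>0$, the Bregman divergence of $\omega$ is

$$D(w',w)=\beta\,\mathrm{KL}(u'\|u)+\sum_b\Big[\mu'_b\|z'_b-z_b\|^2+2(\mu'_b-\mu_b)\langle z_b,z'_b-z_b\rangle\Big].$$

With $t=|\sqrt{\mu'_b}-\sqrt{\mu_b}|$ we have $|\mu_b'-\mu_b|\le2t\sqrt{\mu'_b}+t^2$. So the cross term has absolute value at most $\frac12\mu_b'\|z_b'-z_b\|^2+12t^2$. Using (5) and $\mathrm{KL}(u'\|u)\ge\|\sqrt{u'}-\sqrt u\|^2$, we obtain

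$$D(w',w)\ge q\|\sqrt{u'}-\sqrt u\|^2+\tfrac12\sum_b\mu'_b\|z'_b-z_b\|^2\gtrsim\mathrm{dist}(w,w')^2.\tag{6}$$

In particular, $\omega$ is convex.

Next, $\sqrt{\mu_b}\|z_b'-z_b\|\le\|\sqrt{\mu_b'}z_b'-\sqrt{\mu_b}z_b\|+|\sqrt{\mu'_b}-\sqrt{\mu_b}|$. Hence, for any three points,

$$\sum_b\mu_b(u)\|z'_b-z''_b\|^2\lesssim\mathrm{dist}(w,w')^2+\mathrm{dist}(w,w'')^2.\tag{7}$$

For $g=(g^u,g^z)$, define the local norm

$$\|g\|_u^2=\sum_iu_i(g_i^u)^2+\sum_b\|g^z_b\|^2/\mu_b(u).$$

Note that $|u_i'-u_i|\le2\sqrt{u_i}\,|\sqrt{u_i'}-\sqrt{u_i}|+(\sqrt{u_i'}-\sqrt{u_i})^2$. Combining this with (7) and Young's inequality gives

$$|\langle g,w'-w\rangle|\lesssim\|g\|_u^2+\mathrm{dist}(w,w')^2\qquad\text{whenever }\|g^u\|_\infty\lesssim1.\tag{8}$$

Let $F(w)=(Cz,-C^\top u)$, which is a skew-symmetric linear map. We claim that

$$|\langle F(w'-w),w'-w''\rangle|\lesssim\mathrm{dist}(w,w')^2+\mathrm{dist}(w',w'')^2.\tag{9}$$

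The inner product is a difference of two terms of the form $(u^1-u^2)^\top C(z^3-z^4)$, where all four vectors come from $w,w',w''$. By Cauchy–Schwarz, each has absolute value at most

$$\sum_b\Big(\sum_{i\sim b}|u_i^1-u_i^2|\Big)\|z_b^3-z_b^4\|\le\sum_b\|\sqrt{u^1}-\sqrt{u^2}\|_{(b)}\Big(\sqrt{\mu_b(u^1)}+\sqrt{\mu_b(u^2)}\Big)\|z^3_b-z^4_b\|.$$

Young's inequality, (5) and (7) now give (9).

**Step 2: a cheap estimator of $F$.** For $0\le\ell\le\bar\ell=\lfloor\log_2K\rfloor$, let $C_\ell$ keep the entries of each row whose rank, in decreasing order of absolute value, lies in $[2^\ell,2^{\ell+1})$. Then $C=\sum_\ell C_\ell$. A row of $C_\ell$ has at most $2^\ell$ nonzero entries, each of size at most $2^{-\ell}$. So its Euclidean norm is at most $2^{-\ell/2}$.

For each $\ell$ we keep an *anchor* $w^\ell=(u^\ell,z^\ell)$, and we store $C_\ell z^\ell$ and $C_\ell^\top u^\ell$. Given $w$, we form the following unbiased estimates.

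* *Estimate of $(C_\ell z)_i$.* Pad the row with zeros to $2^\ell$ entries, and choose one entry $j$ uniformly. Return
 $$(C_\ell z^\ell)_i+2^\ell(C_\ell)_{ij}(z_j-z_j^\ell).$$
 The error is at most $4$, and its variance is at most $2^{-\ell}\sum_{b\sim i}\|z_b-z^\ell_b\|^2$.

* *Estimate of $(C_\ell^\top u)_b$.* Restrict $u-u^\ell$ and $u$ to the rows $i\sim b$, and let $v$ be the one with smaller $\ell_1$ norm. Then $(C_\ell^\top u)_b$ equals $(C_\ell^\top v)_b$ plus either the stored value or zero. If $v\ne0$, choose a row $i$ with probability $|v_i|/\|v\|_1$. Replace $(C_\ell^\top v)_b$ by $\operatorname{sign}(v_i)\|v\|_1$ times block $b$ of row $i$ of $C_\ell$. The error has norm at most $2\cdot2^{-\ell/2}\|v\|_1$.

In the second estimate, put $t=\|\sqrt u-\sqrt{u^\ell}\|_{(b)}$. The choice of $v$ gives

$$\|v\|_1\le\min\big\{\mu_b(u),\ 2t\sqrt{\mu_b(u)}+t^2\big\}\le3t\sqrt{\mu_b(u)}.$$

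Summing over $\ell$, we obtain an unbiased estimate $\hat F(w)$ of $F(w)$ in time $\tilde O(N+K)$. By (5) and (7), its error $\xi(w)=\hat F(w)-F(w)$ satisfies

$$\|\xi(w)^u\|_\infty\lesssim1,\qquad\mathbb E\|\xi(w)\|_u^2\lesssim\sum_\ell2^{-\ell}\,\mathrm{dist}(w,w^\ell)^2.\tag{10}$$

**Step 3: the iteration.** Put $\alpha'=\alpha/(2\Omega)$ and $\hat h(w)=h(u)+\langle y,z\rangle+\alpha'\omega(w)$. The domain is compact and convex, and $\hat h$ is continuous and convex. So there is a point $w^*$ solving the variational inequality

$$\langle F(w^*),w-w^*\rangle+\hat h(w)-\hat h(w^*)\ge0\qquad\text{for all }w.\tag{11}$$

Expanding (11) gives

$$h(u^*)+\langle C^\top u^*-y,z\rangle\le h(u)+\langle C^\top u-y,z^*\rangle+\alpha'\Omega$$

for all $(u,z)$. Hence $f(u^*)\le\min f+\alpha/2$.

Put $\theta_\ell=2^{-\ell-2}$ and $\theta=1-\sum_\ell\theta_\ell\ge\frac12$. Start with $w$ and all anchors equal to $(\text{uniform},0)$. In one iteration, define

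$$Q(\cdot)=\theta D(\cdot,w)+\sum_\ell\theta_\ell D(\cdot,w^\ell)+\eta\hat h(\cdot).$$

Using fresh samples each time, compute

$$g=\hat F(w),\quad w'=\arg\min\{\eta\langle g,\cdot\rangle+Q\},\qquad g'=\hat F(w'),\quad w''=\arg\min\{\eta\langle g',\cdot\rangle+Q\}.$$

Then replace $w$ by $w''$. Independently for each $\ell$, replace $w^\ell$ by $w''$ with probability $2^{-\ell}$. Refreshing anchor $\ell$ costs $O(2^\ell N+K)$, so the expected refresh cost per iteration is $\tilde O(N+K)$.

Step 4 shows that both minimizers have $u>0$. Since $Q-(1+\eta\alpha')\omega$ is convex, they satisfy

$$\eta\langle g,w'-w''\rangle+Q(w')+D(w'',w')\le Q(w''),$$

$$\eta\langle g',w''-w^*\rangle+Q(w'')+(1+\eta\alpha')D(w^*,w'')\le Q(w^*).$$

Put $Z=D(w'',w')+\theta D(w',w)+\sum_\ell\theta_\ell D(w',w^\ell)$. Adding the two inequalities gives

$$\begin{aligned}(1+\eta\alpha')D(w^*,w'')\le{}&\theta D(w^*,w)+\sum_\ell\theta_\ell D(w^*,w^\ell)\\&-\eta\big[\langle g',w'-w^*\rangle+\hat h(w')-\hat h(w^*)\big]+\eta\langle g'-g,w'-w''\rangle-Z .\end{aligned}$$

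The square bracket has nonnegative expectation. Indeed, $\mathbb E[g'\mid w']=F(w')$, and skew symmetry gives $\langle F(w'),w'-w^*\rangle=\langle F(w^*),w'-w^*\rangle$. So (11) applies.

Next, write $g'-g=F(w'-w)+\xi(w')-\xi(w)$. Bound the first term by (9), the second by (8) based at $w'$, and the third by (8) based at $w$. With (10), the triangle inequality and (6), this yields

$$\mathbb E\langle g'-g,w'-w''\rangle\lesssim\mathbb E\Big[\mathrm{dist}(w,w')^2+\mathrm{dist}(w',w'')^2+\sum_\ell2^{-\ell}\mathrm{dist}(w',w^\ell)^2\Big]\lesssim\mathbb EZ .$$

Therefore, for a suitable step size $\eta=1/\tilde O(1)$,

$$(1+\eta\alpha')\,\mathbb ED(w^*,w'')\le\theta D(w^*,w)+\sum_\ell\theta_\ell D(w^*,w^\ell).\tag{12}$$

Now set

$$\vartheta=\min\Big\{\frac{\eta\alpha'}{\bar\ell+3},\frac1{2K}\Big\},\qquad c=\frac\theta{1-\vartheta}\le2,\qquad c_\ell=\frac{\theta_\ell}{2^{-\ell}-\vartheta}\le\frac12,$$

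and consider the potential $Y=c\,D(w^*,w)+\sum_\ell c_\ell D(w^*,w^\ell)$. Its value $Y^+$ after one iteration satisfies

$$\mathbb EY^+=\Big(c+\sum_\ell2^{-\ell}c_\ell\Big)\mathbb ED(w^*,w'')+\sum_\ell(1-2^{-\ell})c_\ell D(w^*,w^\ell).$$

The first coefficient equals $1+\vartheta(c+\sum_\ell c_\ell)$, which is at most $1+\eta\alpha'$. So (12) gives $\mathbb EY^+\le(1-\vartheta)Y$.

Initially $Y=\tilde O(1)$. By (6) and Markov's inequality, after $\tilde O(K+1/\alpha)$ iterations $\|u-u^*\|_1$ is negligible w.h.p. Since $|f(u)-f(u^*)|\le\mathrm{poly}(\Gamma)\|u-u^*\|_1^{1/2}$, this $u$ is the required point.

**Step 4: computing the minimizers.** After division by $1+\eta\alpha'$, each minimization has the form

$$\min_{u,z}\ \langle a',u\rangle+\beta'\mathrm{Ent}(u)-\mathcal H(\lambda'u)+\sum_b\big(\mu_b(u)\|z_b\|^2+\langle y'_b,z_b\rangle\big),\qquad\beta'\ge\beta .$$

We alternate between $z$ and $u$.

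*For fixed $u$,* the optimal $z_b$ is the projection of $-y_b'/(2\mu_b(u))$ onto the unit ball. Its squared norm is 2-Lipschitz in $\log\mu_b(u)$.

*For fixed $z$,* put $\bar a_i=a_i'+\sum_{b\sim i}\|z_b\|^2$. The optimality condition is

$$\bar a_i+\beta'\log u_i+\lambda_i'\big(\log(\lambda'_iu_i)-t\big)=\text{const},$$

where $e^t=\sum_j\lambda_j'u_j$, summed over the group of $i$. The last term on the left is read as $0$ when $\lambda'_i=0$. It does not change when $u$ is rescaled. So we may solve with constant $0$ and normalize afterwards. This gives

$$\log u_i=\frac{\lambda_i't-\lambda_i'\log\lambda_i'-\bar a_i}{\beta'+\lambda_i'},\qquad\sum_{i\in\text{group}}\lambda_i'\exp\Big(-\frac{\beta't+\bar a_i+\lambda_i'\log\lambda_i'}{\beta'+\lambda'_i}\Big)=1 .$$

If $\lambda'$ vanishes on a group, no $t$ is needed there. Otherwise the last sum is strictly decreasing in $t$, and we find $t$ by bisection.

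Suppose $\bar a$ changes by at most $\zeta$ in each coordinate. The formulas show that $t$ and each unnormalized $\log u_i$ change by at most $\zeta/\beta'$. So each normalized $\log u_i$ changes by at most $2\zeta/\beta'$. One full alternation is therefore a contraction of $\log u$ in the supremum norm, with factor at most $4q/\beta<1/2$.

The same bound shows that the oscillation of $\log u$ exceeds the largest oscillation among earlier iterates by at most $\mathrm{poly}(\Gamma)$. Hence all bisection intervals have length $\mathrm{poly}(\Gamma)$.

Use $O(\log\Gamma)$ alternations, each with $O(\log\Gamma)$ bisection steps. The resulting pair $(u,z)$ exactly satisfies the optimality conditions of the same convex problem with $a'$ perturbed by a negligible amount. This adds a negligible term to (12), whose accumulated effect on $\mathbb EY$ is also negligible. Each minimization costs $\tilde O(N+K)$.

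Finally, preparing the matrices $C_\ell$ costs $\tilde O(NK)$. This proves the time bound. $\square$

## 6. The algorithm

The next lemma reduces the optimality gap and restores the resistance invariant at the same time.

**Lemma 6 (one phase).** Let $1/\delta=\tilde O(1)$ and $\varepsilon/2\le g\le\mathrm{poly}(\Gamma)$, and suppose $\tau=0$ or $\tau\ge\Gamma^{-2}$. Let $x^*$ be any fixed flow maximizing $J$. Suppose $\nu=\nu^\pi$ satisfies

$$J^*-J(\nu)\le g,\qquad\mathrm{cov}(\nu,x^*)\le20n .$$

Given $\pi$ and $g$, one can compute in expected time $\tilde O(mn)$ a policy whose flow $\nu^+$ satisfies, with probability at least $1-2\delta$,

$$J^*-J(\nu^+)\le\tfrac34g,\qquad\mathrm{cov}(\nu^+,x^*)\le10n .$$

*Proof.* We first treat the linear solves of (T1) as exact. Apply Proposition 4, and assume its conclusions hold. Write $g^*=J^*-J(\nu)\in[0,g]$.

**An exact penalty.** Put $A(x)=J(x)-\langle BV^\pi,x\rangle$. This function is concave and positively homogeneous. For a flow $x$ we have $A(x)=J(x)-J(\nu)\le g^*$.

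The Bellman equation for $\pi$ gives $A(f\nu)=0$ for every $f\ge0$. By superadditivity,

$$A(x+f\nu)\ge A(x)\qquad\text{for }x\ge0,\ f\ge0.\tag{13}$$

Let $x=x(u)$ and $\varphi=\varphi(x)$. By (3), the vector $x+(\varphi+\|\varphi\|_\infty)\nu$ is $1+\|\varphi\|_\infty$ times a flow. So (13) and Proposition 4(i) give

$$A(x)\le(1+\|\varphi\|_\infty)g^*\le g^*+g\,\mathrm{pen}(u).$$

Define the concave function $\Psi(u)=A(x(u))/g-2\,\mathrm{pen}(u)$, and put $\Psi^*=g^*/g$. We have shown that

$$\Psi(u)\le\Psi^*-\mathrm{pen}(u)\quad\text{for all }u\in\Delta_N,\qquad\Psi(u^*)=\Psi^*.\tag{14}$$

**The regularized problems.** Set

$$\theta=\frac n{6M},\qquad\sigma=\frac\theta{\log N},\qquad T=\Big\lceil\frac1{\sigma\theta}\Big\rceil,\qquad\zeta=\frac\theta T .$$

Since $M=\tilde O(n)$, both $T$ and $1/\zeta$ are $\tilde O(1)$. For $k=1,\dots,T$, do the following.

1. Find $u_k\in\Delta_N$ that maximizes, to within $\zeta$, the function
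 $$\Phi_k(u)=8\Psi(u)+\frac1T\sum_{j<k}\langle v_j,u\rangle-\sigma\,\mathrm{Ent}(u).$$
 Put $x_k=x(u_k)$.
2. Use (T2) to find $\tilde R_k(i)\in[R_{\nu+x_k}(i),2R_{\nu+x_k}(i)]$ for all $i\in I$. Define the bonus $v_k$ by $(v_k)_i=\tilde R_k(i)/(2\bar\rho_i)$ for $i\in I$, and by zero on the other rows.

The function $-\Phi_k/(16\Lambda)$ has the form required by Theorem 5. Its data are polynomially bounded, because $\bar\rho_i\ge R_\nu(i)\ge1/(2nH^2)$. The accuracy needed is $\zeta/(16\Lambda)=1/\tilde O(n)$. So all $T$ rounds take expected time $\tilde O(mn)$.

Since $R_{\nu+x_k}(i)\le R_\nu(i)\le\bar\rho_i$, all entries of $v_k$ lie in $[0,1]$.

**The average is nearly optimal.** We have

$$8\Psi(u_k)+1+\theta\ge\Phi_k(u_k)\ge\Phi_k(u^*)-\zeta\ge8\Psi^*-\zeta .$$

Hence $\Psi(u_k)\ge\Psi^*-\frac14$. By concavity, the same holds for $\bar u=\frac1T\sum_ku_k$. Put $\bar x=x(\bar u)$. By (14) and the definition of $\Psi$,

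$$\|\varphi(\bar x)\|_\infty\le\mathrm{pen}(\bar u)\le\tfrac14,\qquad A(\bar x)\ge g^*-\tfrac g4.\tag{15}$$

**The average covers $x^*$.** We use the standard follow-the-regularized-leader argument. Let $\Phi_k^*=\max\Phi_k$ for $k\le T+1$. The function $\Phi_k$ is $\sigma$-strongly concave in $\ell_1$. Evaluating it at the midpoint of $u$ and $u_k$ gives

$$\Phi_k(u)\le\Phi^*_k+\zeta-\tfrac\sigma4\|u-u_k\|_1^2 .$$

Also $\langle v_k,u\rangle\le\langle v_k,u_k\rangle+\|u-u_k\|_1$. Maximizing over $u$, we obtain

$$\Phi^*_{k+1}\le\Phi_k^*+\zeta+\frac{\langle v_k,u_k\rangle}T+\frac1{\sigma T^2}.$$

By (14), $\Phi^*_1\le8\Psi^*+\theta$ and $\Phi_{T+1}^*\ge8\Psi^*+\frac1T\sum_k\langle v_k,u^*\rangle$. Summing over $k$ therefore gives

$$\frac1T\sum_k\langle v_k,u^*\rangle\le\frac1T\sum_k\langle v_k,u_k\rangle+3\theta .$$

Multiply this by $2M$. On the left, $2M\langle v_k,u^*\rangle\ge\mathrm{cov}(\nu+x_k,x^*)$. On the right, $2M\langle v_k,u_k\rangle\le2\,\mathrm{cov}(\nu+x_k,x_k)\le2n$, and $6M\theta=n$. By convexity of $\mathrm{cov}$ in its first argument,

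$$\mathrm{cov}(\nu+\bar x,x^*)\le3n.\tag{16}$$

**The new flow.** Put

$$\nu^+=\tfrac12\big(\bar x+(1+\varphi(\bar x))\nu\big).$$

By (3) and (15), this is a flow, and $\nu^+\ge\frac38(\nu+\bar x)$. So (2) and (16) give $\mathrm{cov}(\nu^+,x^*)\le8n$. By (13) and (15),

$$J^*-J(\nu^+)=g^*-A(\nu^+)\le g^*-\tfrac12A(\bar x)\le\tfrac12g^*+\tfrac18g\le\tfrac58g .$$

**Inexact linear solves.** The algorithm stores the policy $\pi$, and $\nu$ denotes its exact flow. It calls (T1) three times.

* The vector $d\ge\mathbf 1$ is used only to build networks. Its negligible relative error is absorbed by running (T2) with a constant smaller than $2$.
* The error in $V^\pi$ changes each $\Phi_k$ by a uniformly negligible amount. This is absorbed by maximizing to within $\zeta/2$.
* The vector $(1+\varphi(\bar x))d=(\mathrm{Id}-\gamma P_\pi^\top)^{-1}(2\cdot\mathbf 1-B^\top\bar x)$ has entries at least $3/4$. So we obtain a vector $x'\ge0$ that equals $\nu^+$ up to negligible relative error in each entry.

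We output the policy $\pi'$ proportional to $x'$ at each state. The vector $B^\top x'-\mathbf 1$ is negligible, and $(\mathrm{Id}-\gamma P_{\pi'}^\top)^{-1}$ has nonnegative entries. So the exact flow of $\pi'$ also equals $\nu^+$ up to negligible relative error in each entry.

By (2), and since $\mathcal H$ is monotone and homogeneous, this changes $\mathrm{cov}$ and $J$ negligibly. The slack between $8n$ and $10n$, and between $\frac58g$ and $\frac34g$, covers the change. $\square$

**Proof of Theorem 1.** If $\tau<\Gamma^{-2}$, replace it by $0$. This changes the value of every policy by at most $\tau H\log m\le\varepsilon/16$. Fix a flow $x^*$ maximizing $J$, and let $\nu_0$ be the flow of the uniform policy.

*Establishing the invariant.* Put $x^{(j)}=(1-2^{-j})\nu_0+2^{-j}x^*$ and $j_0=\lceil\log_2H\rceil$. By (2),

$$\mathrm{cov}(\nu_0,x^{(j_0)})\le n+2^{-j_0}\cdot2nH\le3n .$$

Suppose the current flow $\nu$ has $\mathrm{cov}(\nu,x^{(j)})\le10n$ for some $j\ge1$. Since $x^{(j-1)}\le2x^{(j)}$, it has $\mathrm{cov}(\nu,x^{(j-1)})\le20n$.

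Run Lemma 6 with zero rewards, zero temperature and $g=1$. Every flow is optimal for that objective, so the lemma applies with $x^{(j-1)}$ as the fixed optimal flow. It returns $\nu^+$ with $\mathrm{cov}(\nu^+,x^{(j-1)})\le10n$. The algorithm never needs to know these flows. After $j_0$ phases we have $\mathrm{cov}(\nu,x^*)\le10n$.

*Optimizing.* Now use the true objective. Every flow has gap at most $g=nH(2+\log m)$. Apply Lemma 6 repeatedly, replacing $g$ by $\frac34g$ each time, until $g\le\varepsilon/2$.

There are $O(\log\Gamma)$ phases in all. For a small enough $\delta=\Theta(1/\log\Gamma)$, they all succeed with probability at least $0.9$. Abort the run if a phase produces an invalid policy, or if the time exceeds ten times its expected bound. Then one run takes time $\tilde O(mn)$ and succeeds with probability at least $0.8$.

Make $O(\log\Gamma)$ independent runs, and evaluate their outputs with (T1). Return the policy with the largest estimate of $J$, together with its estimated value vector. W.h.p. its gap is at most $\varepsilon/2$ plus a negligible amount. By (1), and allowing for the initial change of $\tau$, both claimed error bounds hold. $\square$
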